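\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,url}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\T{\mathbb T}\def\D{\mathbb D}\def\Leb{\mathrm{Leb}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cI{\mathcal I}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\cY{\mathcal Y}\def\one{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title{Coexistence of positive metric entropy and invariant tori\\ for the double pendulum}
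\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the planar double pendulum has positive entropy with respect to the Liouville measure, for an open set of masses, lengths and energies. On the same energy levels, quasi-periodic tori fill a set of positive measure. The proof goes through an entropy criterion for area preserving maps that needs no globally invariant cone field.
\end{abstract}

\begin{theo}[Main result]\label{main}
Consider the planar double pendulum with masses $m_1,m_2$, lengths $l_1,l_2$ and gravity $G$, on the energy level $E>0$. Put
\[\mu=\frac{m_1}{m_2},\qquad r=\frac{|l_1-l_2|}{l_1+l_2},\qquad g=\frac{m_2G(l_1+l_2)}{2E}.\]
There is $A>0$ such that for every $\eta\in(0,\frac14)$, if $r>0$ is small enough and
\[0<\mu<r^A,\qquad r^{\frac12-\eta}<g<r^{\eta},\]
then on this energy level:
\begin{enumerate}
\item the flow has positive metric entropy,
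\item quasi-periodic invariant tori fill a set of positive measure.
\end{enumerate}
\end{theo}

The two point masses sit at $Q_1=l_1e^{i\vartheta}$ and $Q=e^{i\vartheta}(l_1+l_2e^{i\psi})$ in the vertical plane $\C$. The energy is
\[\tfrac12m_1|\dot Q_1|^2+\tfrac12m_2|\dot Q|^2+G\,\Im(m_1Q_1+m_2Q).\]
The levels considered are closed analytic $3$-manifolds, and ``measure'' refers to their normalized Liouville measure. Let $\Lambda$ be the top Lyapunov exponent. By Pesin's formula \cite{Pe77}, the \emph{metric entropy} is the integral of $\Lambda$. So the first item says that $\Lambda>0$ on a set of positive measure. The hypotheses describe a pendulum with nearly equal rods, a light elbow and a large energy.

\begin{remark}\label{quant}
The proof gives more. The set $\{\Lambda>0\}$ and the union of the tori both have measure at least $cg$, for a constant $c>0$. In the units where $m_2=l_1+l_2=2E=1$, the entropy is at least
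$\big(\frac2\pi-o(1)\big)\,r\log(g^3/r^2)$ as $r\to0$.
\end{remark}

\section{Introduction}
\subsection{History of the problem}
A Hamiltonian system with two degrees of freedom is expected to have, as a rule, both a regular and a chaotic part of positive volume. KAM theory accounts for the first part. For a long time, the two could be obtained together only in systems built for that purpose. Przytycki \cite{Pr82} constructed such a smooth surface map, following Katok \cite{Ka79}, and Donnay \cite{Do88} constructed a geodesic flow. Berger and Turaev \cite{BT19} produced positive entropy by a smooth perturbation near any elliptic point. Berger \cite{Be21} obtained analytic examples of coexistence on all closed surfaces. In these constructions the chaotic region is enclosed by exact invariant curves or surfaces, which a given mechanical system has no reason to possess.

The situation changed in 2026, when positive entropy was proved for the standard map at all large parameters, in a preprint of OpenAI \cite{OAI26}. Slijep\v cevi\'c \cite{Sl26} then gave a quantitative version. Both proofs concern that explicit map of the torus.

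The double pendulum is the usual textbook example of mechanical chaos, and its exponent has been measured in the laboratory \cite{SGWY92}. Non-integrability and chaotic invariant sets were obtained in various ranges of parameters, by Melnikov's method or by variational methods \cite{Bu86,Du94,BN97}. These methods do not give sets of positive measure. Positivity of the metric entropy at large energy has been expected; Knill \cite{Kn15} records this belief, for a pendulum made of two equal rods, and describes a proof as out of reach. For point masses it reads:

\begin{conjecture}\label{conj}
For all masses and lengths, the double pendulum has positive metric entropy on every sufficiently high energy level.
\end{conjecture}

As far as we know, positive metric entropy was not known for a single choice of masses, lengths and energy. Theorem~\ref{main} gives it on an open set, with no perturbation of the equations. It does not prove Conjecture~\ref{conj}: equal masses are not covered, and we give no explicit bound on $r$. Some more complicated linkages are known to be Anosov \cite{HM03,Ko16}. They have positive entropy, but no regular part.

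\subsection{Idea and structure of the proof}
As $\mu\to0$, the mass $m_2$ falls freely in the annulus $r\le|Q|\le1$ and bounces on its boundary. This kind of limit goes back to Birkhoff and Arnold, and was used for linkages in \cite{Ko16}. An orbit close to a diameter precesses slowly under gravity, in a nearly integrable way, and is confined by KAM tori. From time to time it hits the small inner disk, which sends it in a new direction. The return map to the inner disk is therefore, on most of its domain, a dispersing reflection followed by a shear of size $M=g^3/r^2$. We do not describe it elsewhere, namely at grazing collisions, near a separatrix and along very long flights. Any of these could exchange the stable and unstable directions.

In \textsection\ref{S2} we prove Theorem~\ref{crit}, which says that such a map has exponent close to $\log M$ on most of its domain. The scheme is that of \cite{OAI26}. It compares growth with its maximal rate and uses two estimates: the two ends of an orbit with nearly maximal growth are nearly independent (\textsection\ref{Sbridge}), and two adjacent orbits with nearly maximal growth rarely cancel (\textsection\ref{Scancel}). The change of variables in the first estimate, and the matching of scales in the second, also come from \cite{OAI26}. Closing the argument with a quadratic inequality at fixed parameter is due to \cite{Sl26}.

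Our map is discontinuous, has unbounded derivative and is partly unknown, so we use no statement from these papers. Three points differ from them. First, the unknown steps enter only through a weight, which measures their radius of analyticity. Second, cancellations are ruled out by a sign:
\begin{center}\emph{Each reflection on the disk bends the mismatch between the stable and\\ unstable directions the same way, whether it lies in the past or in the future.}\end{center}
Third, the sum over scales (\textsection\ref{Sscales}) is done by a variance inequality and a greedy growth of intervals.

In \textsection\ref{S3} we check the hypotheses of Theorem~\ref{crit} for the pendulum itself, uniformly in $\mu>0$, and deduce Theorem~\ref{main}.

\section{An entropy criterion for rare collisions with a disk}\label{S2}
\subsection{Statement of the criterion}
Let $\T=\R/2\pi\Z$. Let $\Sigma$ be a finite disjoint union of copies of $\T\times(-1,1)$, with coordinates $(a,b)$, form $\Omega=da\wedge db$ and normalized area $\Leb$. A particle that meets the unit disk with direction $a$ and impact parameter $b$ leaves with direction $a+\theta(b)$, where $\theta(b)=\pi+2\arcsin b$. The function $\theta'$ is holomorphic and has no zero on the unit disk $\D\subset\C$, and
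\begin{equation}\label{concave}
\theta'\ge2,\qquad (1/\theta')''\le-\tfrac12\qquad\text{on }(-1,1).
\end{equation}

We consider a sequence of numbers $M\to\infty$ and a sequence of maps $F$, and we omit the index. Each $F$ is an injective, analytic, symplectic map from an open subset of full measure of $\Sigma$ into $\Sigma$. We write $z_j=F^j(z)$.

A map is \emph{$T$-regular} at $z$ if it is defined on the real ball of radius $1/T$ about $z$, and extends holomorphically to the complex ball with derivative bounded by $T$. A composition of a $T$-regular and a $T'$-regular map is $TT'$-regular. Put
\[W(z)=\inf\{t\ge1:\ F\text{ is $M^t$-regular at }z\}.\]
The function $M^{-W}$ is $1$-Lipschitz.

We are also given an \emph{incoming chart} $\Phi^-$ and an \emph{outgoing chart} $\Phi^+$ on each component of $\Sigma$. They depend on the index, and are holomorphic, symplectic and real on real points. We assume that there are a finite set $Z\subset\T$ and a complex neighborhood $\mathcal U$ of $\T\setminus Z$ such that, on each compact subset of $\mathcal U\times\D$, the charts are defined for large $M$ and
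\[\Phi^-(x,y)\to(x,y),\qquad \Phi^+(x,y)\to(x-\theta(y),y)\qquad\text{uniformly}.\]
Let $x^\pm$ be the first coordinate of $(\Phi^\pm)^{-1}$.

\begin{definition}\label{good}
Let $\rho,\sigma\in(0,\frac1{100}]$. A point $z$ is \emph{$(\rho,\sigma)$-good} if the following holds.
\begin{enumerate}
\item $z=\Phi^+(x_0,y_0)$ and $F(z)=\Phi^-(x_1,y_1)$, where $x_0,x_1$ are at distance at least $\sigma$ from $Z$, $|y_0|\le1-\sigma$ and $|y_1|\le1-10\rho$.
\item There are $\lambda\in\R$ and holomorphic functions $\varphi,K$ on $\{|x-x_0|<\sigma\}$, real on real points, with
\[\sigma M\le|\lambda|\le M/\sigma,\qquad|\varphi'^2-1|\le\tfrac1{10},\qquad|K'/\lambda-1|\le\tfrac1{10}.\]
\item The map $(\Phi^-)^{-1}\circ F\circ\Phi^+$ is defined at the real points of the bidisk
\[D=\{|x-x_0|<\rho/|\lambda|,\ |y-y_0|<\rho(1-|y_0|)\}.\]
It extends holomorphically to $D$, where it is $M^{-20}$-close to the shear
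\begin{equation}\label{shear}
\cL(x,y)=\Big(\varphi(x),\frac{y+K(x)}{\varphi'(x)}\Big).
\end{equation}
\end{enumerate}
\end{definition}

The condition gets weaker when $\rho$ or $\sigma$ decreases. For large $M$, the real points of $\Phi^+(\frac1{10}D)$ are $(\rho/2,\sigma/2)$-good, where $\frac1{10}D$ is the concentric bidisk.

A sequence of $C^1$ graphs $a=\gamma(b)$ over a compact interval $B\subset(-1,1)$, one for each $M$, is \emph{admissible} if $\sup|\gamma'|\to0$. Proportions on a graph are measured with $db$.

\begin{theo}\label{crit}
Assume the following.
\begin{itemize}
\item[\rm(H1)] There is a function $\omega$ with $\omega(\rho)\to0$ as $\rho\to0$ such that, for all $\rho$ and $B$, there is $\sigma>0$ with this property: on every admissible sequence over $B$, the proportion of points that are not $(\rho,\sigma)$-good is at most $\omega(\rho)+o(1)$.
\item[\rm(H2)] There is $W_*$ such that $\int\max(W-W_*,0)\,d\Leb\to0$.
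\end{itemize}
Then the top Lyapunov exponent $\Lambda_F$ of $F$ satisfies $\Lambda_F/\log M\to1$ in $L^1(\Leb)$.
\end{theo}

\subsection{Wide points, weights and shortfall}
Fix $\rho_0\le\frac1{400}$ with $\omega(4\rho_0)<2^{-30}$.

\begin{lemma}\label{freq}
For every $n_0$ there is $\sigma>0$ such that, for large $M$, the following set $\mathcal G$ has measure at least $1-2^{-n_0}$. A point $z$ is in $\mathcal G$ if $z_0,\dots,z_{n_0-1}$ are all $(2\sigma,2\sigma)$-good and at least nine tenths of them are $(2\rho_0,2\sigma)$-good.
\end{lemma}
\begin{proof}
We claim that for every finite $J\subset\N$, every $B$ and every $\delta>0$, there is $\sigma$ such that, on admissible sequences over $B$, the proportion of points for which no $z_j$, $j\in J$, is $(2\rho_0,2\sigma)$-good is at most $2^{-30|J|}+\delta+o(1)$.

This is trivial for $J=\emptyset$, and we argue by induction on $\max J$. Take $\rho\le\rho_0$ with $\omega(\rho)<\delta/2$. Take $\sigma_1$ given by (H1) for both $\rho$ and $4\rho_0$. Cut $[-1+\rho,1-\rho]$ into finitely many intervals of length at most $\rho/20$. By \eqref{shear}, a $(\rho,\sigma_1)$-good point of the graph, not $M^{-1/2}$-close to its ends, lies in an arc that $F$ maps onto a graph over one of these intervals. The image has slope $o(1)$ and the distortion is $1+o(1)$. Two such arcs are equal or have disjoint interiors.

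The induction hypothesis applies to the images, with $\{j-1:j\in J,\ j>0\}$ and $\delta/2$. It does so uniformly, since it holds for every admissible sequence. Moreover, an arc that contains a $(4\rho_0,\sigma_1)$-good point consists of $(2\rho_0,\sigma_1/2)$-good points. The other arcs fill a proportion at most $2^{-30}$. This gives the extra factor when $0\in J$, and proves the claim.

Sum over the sets $J\subset[0,n_0)$ with $|J|\ge n_0/10$, and integrate over the segments $a=\mathrm{const}$. The second condition defining $\mathcal G$ fails on a set of measure at most $4^{-n_0}$, up to an arbitrarily small error. The first fails on a set of arbitrarily small measure, by (H1) and invariance.
\end{proof}

From now on we use the constants
\[\beta=10^{-5},\qquad\beta_0=10^{-8},\qquad L=2^{10},\qquad\alpha=\beta_0/(1000L).\]
We take a large power of two $n_0\ge1/\alpha$, then $\sigma$ from Lemma~\ref{freq}, then $M$ large. In \textsection\ref{S2}, the letter $C$ denotes constants that depend only on $\rho_0$ and $\Sigma$. The constants in $c$, $O(\cdot)$ and $\asymp$ may depend on $\sigma$.

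We say \emph{good} for $(\sigma,\sigma)$-good and \emph{wide} for $(\rho_0,\sigma)$-good. At a good point, $\|DF\|\asymp M$ and $W\le2$. A vector with slope $|da/db|\le1$ is expanded by a factor $\asymp M$, and its image has slope $o(1)$. The most contracted direction has slope $-\theta'(b)+o(1)$. Put
\[\chi=\min\big(1,M^{3n_0}\operatorname{dist}(\cdot,\mathcal G)\big),\qquad\epsilon_M=(\log M)^{-1/2},\qquad w=1+\epsilon_M+2\chi W.\]
If $\chi(z)<1$, then $z_0,\dots,z_{n_0-1}$ are good and nine tenths of them are wide. Hence
\begin{equation}\label{weight}
w-\log_M\|DF\|\ge\chi W,\qquad W\le2+\chi W.
\end{equation}
Write $w_j=w(z_j)$, and similarly for $W$ and $\chi$. For integers $s\le t$ define the growth and the \emph{shortfall}
\[d(s,t)=\log_M\|DF^{t-s}(z_s)\|,\qquad X(s,t)=\sum_{s\le j<t}w_j-d(s,t).\]
The shortfall is superadditive, and $X(s,t)\ge\sum_{s\le j<t}\chi_jW_j\ge0$. In particular it increases with the interval. Recall that a matrix in $SL_2$ has the same norm as its inverse. By Cauchy's estimates and the inverse function theorem:
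\begin{equation}\label{local}
\parbox{0.85\textwidth}{$F$ near $z_j$ and $F^{-1}$ near $z_{j+1}$ are holomorphic on the balls of radius $M^{-10W_j}$, with first and second derivatives bounded by $M^{10W_j}$.}
\end{equation}

\subsection{Curves at hyperbolic times}
Let $v$ be a unit vector at $z$. Put $\gamma_j(\tau)=F^j(z+\tau v)$, $v_j=\gamma_j'(0)$ and $U_j=|v_j|$. The \emph{deficit} of step $j$ is
\[e_j=w_j-\log_M(U_{j+1}/U_j)\ge\chi_jW_j.\]
Thus $W_j\le2+e_j$, and $z_j$ is good if $e_j<1$. A time $n\ge400$ is \emph{hyperbolic} if $\sum_{j\le i<n}e_i\le\beta(n-j)$ for all $0\le j<n$. By the one-sided maximal inequality (Pliss' lemma), at most $\beta^{-1}\sum_{j<N}e_j$ times in $[400,N]$ are not hyperbolic. The same notions apply to $F^{-1}$, where the step from $z_{j+1}$ to $z_j$ has weight $w_j$.

\begin{lemma}\label{growth}
Let $n$ be a hyperbolic time.
\begin{enumerate}
\item[\rm(i)] For $j\le n$, the curves $\gamma_i$, $i\le j$, extend holomorphically to
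\[|\tau|\le R_j:=M^{-30-20\beta(n-j)}/U_j,\]
and there $|\gamma_i'-v_i|\le M^{-10}U_i$.
\item[\rm(ii)] Let $n-200\le j\le n$. Write $\gamma_j=\Phi^-(x,y)$ and $u=y'(0)$. Then $|u|\asymp U_j$. If the step leading to $z_j$ is $(\rho,\sigma)$-good, with $\rho\in\{\sigma,\rho_0\}$, then $\gamma_j$ extends holomorphically to $|\tau|\le\rho(1-|y(0)|)/(4|u|)$, and there
\[y'=(1+o(1))u,\qquad|x'|\asymp|u|/M.\]
\end{enumerate}
For real $\tau$ the extensions are the true iterates. The same holds for $F^{-1}$, with $\Phi^+$ in place of $\Phi^-$.
\end{lemma}
\begin{proof}
(i) For $i<k\le j$, hyperbolicity gives
\[W_i\le2+\beta(n-i),\qquad U_i\le M^{\beta(n-i)-(j-i)}U_j,\qquad\|DF^{k-i-1}(z_{i+1})\|\,U_i\le M^{\beta(n-i)}U_k.\]
Suppose that the estimate holds for all $i<k$. Then $|\gamma_i-z_i|\le2U_iR_j<M^{-10W_i}$, so \eqref{local} applies. We have
\[\gamma_k'-v_k=\sum_{i<k}DF^{k-i-1}(z_{i+1})\big(DF(\gamma_i)-DF(z_i)\big)\gamma_i'.\]
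Therefore
\[\frac{|\gamma_k'-v_k|}{U_k}\le4\sum_{i<k}M^{20+11\beta(n-i)}U_iR_j\le4M^{-10}\sum_{i<j}M^{-(1-12\beta)(j-i)}\le M^{-10}.\]

(ii) The $400$ steps before time $n$ are good, and each multiplies $U_i$ by at least $M^{0.99}$. So (i) controls $\gamma_{j-200}$ on a disk much larger than the one in (ii). We follow the last $200$ steps.

Write $\gamma_i=\Phi^+(\tilde x,\tilde y)$. Suppose that $\tilde x'$ is constant up to a factor $1+o(1)$ and that $|\tilde y'|\le M^{1/2}|\tilde x'|$. While $(\tilde x,\tilde y)$ stays in $\frac12D$, formula \eqref{shear} shows that $\gamma_{i+1}=\Phi^-(x,y)$ satisfies
\[x'=(1+o(1))\varphi'(x_0)\,\tilde x',\qquad y'=(1+o(1))\frac{K'(x_0)}{\varphi'(x_0)}\,\tilde x'.\]
The assumption on $\tilde x',\tilde y'$ holds for $i=j-200$ by (i), because $U_{i+1}\ge M^{0.99}U_i$ forces $|\tilde x'(0)|\ge M^{-0.02}U_i$. It holds at the later times $i<j$, because the curve has diameter $o(1)$ and $(\Phi^+)^{-1}\Phi^-$ tends to $(x+\theta(y),y)$. Finally, $\tilde x$ moves by $o(1/M)$ if $i<j-1$, and by at most $\rho/(3|\lambda|)$ if $i=j-1$. So the curve stays in $\frac12D$.

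The inverse of $\cL$ has the same form, and the proof for $F^{-1}$ is the same. In that case the factor $1-|y(0)|$ keeps the last curve in $\frac12D$.
\end{proof}

\subsection{The two ends of a fast orbit are nearly independent}\label{Sbridge}
For a function $f\ge0$, let $f^*(z)$ be its supremum on the ball of radius $M^{-N/5}$ about $z$.

\begin{proposition}\label{bridge}
For $N\ge1000n_0$ and bounded Borel functions $f,\tilde f\ge0$,
\[\int_{\{X(0,N)\le\beta_0N\}}f\cdot\tilde f\circ F^N\,d\Leb\le C\int f^*d\Leb\int\tilde f^*d\Leb.\]
\end{proposition}
It matters that $C$ does not depend on $\sigma$. This is the purpose of wide points.
\begin{proof}
Suppose that $X(0,N)\le\beta_0N$. Among $\partial_a,\partial_b$ there is a vector $v$ at $z_0$ whose deficits over $[0,N]$ sum to at most $2\beta_0N$. There is likewise a vector $\tilde v$ at $z_N$ for $F^{-1}$. Call $k\in[N/4,3N/4]$ a \emph{crossing time} if $k$ is hyperbolic for $v$, $N-k$ is hyperbolic for $\tilde v$, and $z_{k-1},z_k$ are wide.

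At most $\beta_0N$ times have $\chi=1$. Cut $[0,N)$ into blocks of length $n_0$, with an offset such that at most $\beta_0N/n_0$ blocks start at such a time. We see that at most $0.11N$ times are not wide. So there are at least $N/4$ crossing times. By averaging over $k$, it suffices to bound the integral over the set where a given $k$ is a crossing time for given $v,\tilde v$.

We take $z_k$ as the variable. Its coordinate satisfies $|b|\le1-9\rho_0$. By Lemma~\ref{growth}(ii), it lies on two graphs over the $\rho_0^2$-neighborhood of $b$. The first is the image by $F^k$ of a segment parallel to $v$, and has slope $o(1)$. The second is the image by $F^{k-N}$ of a segment parallel to $\tilde v$, and has slope $-\theta'+o(1)$. Both segments are much shorter than $M^{-N/5}$.

Cut $\{|b|\le1-9\rho_0\}$ into at most $C$ bands $\T\times B$, of equal width at most $\rho_0^2$. Work in one band, and call the restrictions of these graphs \emph{leaves}. Let $\zeta$ be the coordinate that is constant along $v$. The leaves of the first family are level curves of the submersion $\zeta\circ F^{-k}$, so they are equal or disjoint. Since $F$ is symplectic, $|\partial_a(\zeta\circ F^{-k})|=|db(\gamma_k')|$. This is constant on a leaf up to a factor $1+o(1)$. Hence the projection $\pi$ along the leaves onto the middle circle of the band satisfies $\frac12\le|\partial_a\pi|\le2$. The same holds for the projection $\tilde\pi$ along the second family.

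The slopes of the two families differ by at least $1$, and two leaves of different families meet at most once. So $(\pi,\tilde\pi)$ is injective and has Jacobian at least $\frac14$. The integral over the band is therefore at most
\[C\int\sup_{\pi^{-1}(t)}f\circ F^{-k}\,dt\ \int\sup_{\tilde\pi^{-1}(t)}\tilde f\circ F^{N-k}\,dt.\]
The first supremum is at most $f^*\circ F^{-k}$ at every point of the leaf. By the bound on $\partial_a\pi$ and invariance, the first factor is at most $C\int f^*d\Leb$. The second is treated in the same way.
\end{proof}

\subsection{Concavity makes cancellations rare}\label{Scancel}
Let $\cC_n$ be the set of points carrying a unit vector $\xi$ such that
\[\log_M|DF^n\xi|\le\beta_0n-\sum_{0\le j<n}w_j,\qquad\log_M|DF^{-n}\xi|\le\beta_0n-\sum_{-n\le j<0}w_j.\]

\begin{proposition}\label{cancel}
For $n\ge1/\beta_0$ we have $\Leb(\cC_n)\le M^{-n/100}$.
\end{proposition}
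\begin{proof}
One of the vectors $v=\partial_a,\partial_b$ satisfies $|\Omega(v,\xi)|\ge\frac12$. We fix $v$ and a line parallel to it, and estimate the length of the corresponding part of $\cC_n$ on this line. The line is parametrized by $\tau$, and in Steps 1--3 the point considered is $\tau=0$. Put $\xi_j=DF^j\xi$.

\smallskip\noindent\emph{Step 1: pairs of times with comparable growth.}
Since $U_{\pm n}|\xi_{\pm n}|\ge\frac12$, the deficits of $v$ sum to at most $2\beta_0n$ on each side of $0$. The numbers $e_j'=w_j-\log_M(|\xi_j|/|\xi_{j+1}|)\ge\chi_jW_j$, for $0\le j<n$, sum to at most $\beta_0n$. Call $t\in[0,n-6]$ \emph{clean} if every $j\in[t,t+5]$ is hyperbolic and has $e_j'\le\beta$. Define clean times $s<0$ symmetrically. On each side, at least $0.98n$ times are clean.

For clean $t>0$, the intervals $(\log_MU_t-1+\beta,\log_MU_t]$ are disjoint and lie in $[0,1.001n]$. Their union has length at least $0.97n$. The same holds for $s<0$. So we can choose $m=\lceil n/20\rceil$ points in both unions, at mutual distance at least $10$. Each gives clean times $s<0<t$ with $|\log_M(U_s/U_t)|\le1$. If this quantity exceeds $\frac12$, we move the time with the smaller growth one step away from $0$. Then
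\begin{equation}\label{match}
|\log_M(U_s/U_t)|\le0.501.
\end{equation}
For $t\le j\le t+3$ we have $e_j,e_j'\le\beta$. Decomposing $v_j$ along $\xi_j$ and its normal gives $U_{j+1}\le U_j+M^{w_j}/|\xi_j|$. Hence
\begin{equation}\label{xi}
|\xi_j|\le2M^\beta/U_j,\qquad|\xi_{j+1}|\le M^{\beta-1}|\xi_j|.
\end{equation}
The symmetric bounds hold near $s$.

\smallskip\noindent\emph{Step 2: the mismatch function.}
Let $f,\tilde f$ be functions defined near a point of the line, with nonzero derivatives $f',\tilde f'$ along it. Put
\[\langle f,\tilde f\rangle=\frac{df\wedge d\tilde f}{f'\tilde f'\,\Omega}.\]
This is a function of $\tau$, which can be computed in any symplectic coordinates. If $(\tau,\tau^\perp)$ are linear symplectic coordinates, it equals $\partial_{\tau^\perp}\tilde f/\tilde f'-\partial_{\tau^\perp}f/f'$. So $\langle f_1,f_2\rangle+\langle f_2,f_3\rangle=\langle f_1,f_3\rangle$. With $x_j^\pm=x^\pm\circ F^j$, define for $s<0<t$
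\[\Theta_{s,t}=\langle x_s^-,x_t^+\rangle,\qquad\Delta_t=\langle x_{t-1}^+,x_t^+\rangle,\qquad\Delta_s=\langle x_s^-,x_{s+1}^-\rangle.\]
Thus $\Theta_{s-1,t+1}=\Delta_{s-1}+\Theta_{s,t}+\Delta_{t+1}$.

Let $j>0$ be such that $z_j$ is good and Lemma~\ref{growth}(ii) applies to $j-1$ and $j$. We claim that $\Delta_j$ is holomorphic on $|\tau|\le c/U_j$ and
\begin{equation}\label{Delta}
\Delta_j'(0)=O(1/U_j),\qquad\Delta_j''(0)\ge\tfrac12-o(1),\qquad\Delta_j'''=O(U_j)\ \text{ on this disk}.
\end{equation}
The first coordinate of $\cL$ depends only on $x$. So $\langle x_{j-1}^+,x_j^-\rangle$ comes only from the error $M^{-20}$, and it is $O(M^{-10}U_j^{-2})$. Next write $\gamma_j=\Phi^-(x,y)$ and $f=x^+\circ\Phi^-=x+\theta(y)+o(1)$. Then
\[\langle x_j^-,x_j^+\rangle=\frac{f_y}{x'(f_xx'+f_yy')}=\frac1{x'y'}-\frac{f_x}{y'(f_xx'+f_yy')}=\frac1{x'y'}-\frac{1/\theta'(y(0)+u\tau)+o(1)}{u^2}.\]
In the term $1/(x'y')$, replace $(x,y)$ by $\cL\circ(\Phi^+)^{-1}\circ\gamma_{j-1}$. This costs $O(M^{-10}U_j^{-2})$. The new term is holomorphic on the larger disk $|\tau|\le c/U_{j-1}$, where it is $O(1/(U_{j-1}U_j))$. So its first three derivatives are $O(1/U_j)$, $O(1/M)$ and $O(U_j/M^2)$. Cauchy's estimates for the remaining terms, together with \eqref{concave}, give \eqref{Delta}.

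For $j<0$ write $\gamma_j=\Phi^+(x,y)$ and use $x^-\circ\Phi^+=x-\theta(y)+o(1)$. The same computation gives
\[\langle x_j^-,x_j^+\rangle=-\frac1{x'y'}-\frac{1/\theta'(y(0)+u\tau)+o(1)}{u^2}.\]
The last term has the same sign as before, so \eqref{Delta} also holds for $j<0$.

\smallskip\noindent\emph{Step 3: an alternative.}
Fix a pair $(s,t)$ from Step 1. For $i=0,1,2$ put $\Theta_i=\Theta_{s-i,t+i}$ and $V_i=\max(U_{s-i},U_{t+i})$. We have
\begin{gather}
|\Theta_i(0)|\le M^{0.01}V_i^{-2},\qquad\Theta_i'''=O(V_i)\ \text{ on }|\tau|\le c/V_i,\label{T1}\\
|\Theta_{i+1}'(0)-\Theta_i'(0)|\le M^{-0.49}V_i^{-1},\qquad\Theta_{i+1}''(0)-\Theta_i''(0)\ge\tfrac12\qquad(i=0,1).\label{T2}
\end{gather}
Line \eqref{T2} follows from \eqref{Delta} and \eqref{match}. We prove \eqref{T1} for $i=0$; the other two cases are identical.

For the first bound, insert the linear function $\Omega(\xi,\cdot)$ between $x_s^-$ and $x_t^+$. Its bracket with $x_t^+$ is $O(|dx^+(\xi_t)|/U_t)$. By \eqref{shear}, $dx^+(\xi_t)=O(|\xi_{t+1}|+M^{-10}|\xi_t|)$. So by \eqref{xi} this bracket is $O(M^{2\beta-1}U_t^{-2})$. The same holds at $s$, and \eqref{match} gives the bound.

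For the second bound, let $f_j$ be the composition of $F^j$ with the unit linear form that equals $U_j$ on $v_j$. Write $\Theta_{s,t}$ as the sum of the following terms:
\begin{itemize}
\item the $\Delta_j$ with $s\le j<s+199$ or $t-199<j\le t$;
\item $\langle x_{s+199}^-,f_{s+199}\rangle$ and $\langle f_{t-199},x_{t-199}^+\rangle$;
\item the $\langle f_j,f_{j+1}\rangle$ with $s+199\le j\le t-200$.
\end{itemize}
The first two kinds have third derivative $O(V_0)$, by \eqref{Delta} and Lemma~\ref{growth}(ii). For $j\ge0$, Lemma~\ref{growth}(i) and \eqref{local} bound $\langle f_j,f_{j+1}\rangle$ by $4M^{11W_j}U_{j+1}^{-2}$ on $|\tau|\le R_{j+1}$. Half of this disk contains $|\tau|\le1/U_t$, and there the third derivative is at most
\[CM^{112+71\beta(t-j)}U_{j+1}\le CM^{113-(1-72\beta)(t-j)}U_t.\]
The sum over $t-j\ge200$ is $o(U_t)$. Negative $j$ are treated symmetrically. This proves \eqref{T1}.

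It follows that, for one of the pairs $(\Theta,V)=(\Theta_i,V_i)$, one of these conditions holds at $\tau=0$:
\begin{itemize}
\item[(a)] $|\Theta|\le M^{0.01}V^{-2}$ and $|\Theta'|\ge M^{0.5}V^{-1}$;
\item[(b)] $|\Theta'|\le M^{-0.48}V^{-1}$ and $|\Theta''|\ge\frac14$.
\end{itemize}
Indeed, if (a) fails for $i=1,2$, then \eqref{T2} gives the first inequality of (b) for $i=0,1$, and the second for at least one of them.

\smallskip\noindent\emph{Step 4: covering.}
For each of the $m$ pairs, record the two times defining $\Theta$, the letter (a) or (b), and $\lfloor\log_2V\rfloor$. This list is the \emph{type} of the point. The times and the numbers $V$ form strictly monotone sequences, so there are at most $(C\log M)^n$ types. Successive values of $V$ have ratio at least $M^5$.

Let $\mathcal E$ be the set of points of the line with a given type, and consider one of the $m$ entries. The function $\Theta$ is given by the same formula at all points of $\mathcal E$. Let $I$ be an interval of length $M^{-0.1}/V$ that meets $\mathcal E$. By \eqref{T1}, $\Theta''$ varies by $o(1)$ on $I$, and $\Theta'$ is within $o(1/V)$ of an affine function.

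In case (a), $\mathcal E\cap I$ lies in at most two intervals on which $|\Theta'|\ge M^{0.5}/(8V)$. In case (b), $|\Theta''|\ge\frac18$ on $I$. In both cases, $\mathcal E\cap I$ is covered by two intervals of length $M^{-0.4}/V$. Using the $m$ entries in turn, we find that $\mathcal E$ has length at most $C(4M^{-0.3})^m$. We conclude by summing over types and integrating over lines.
\end{proof}

\subsection{Summing over scales: proof of Theorem~\ref{crit}}\label{Sscales}
For a power of two $n\ge n_0$, put
\[X_n=X(0,n)/n,\qquad Y_n=e^{-X_n},\qquad p_n=1-\int Y_n^2\,d\Leb,\qquad q_n=p_{Ln}-p_n.\]
By superadditivity and convexity, $Y_{kn}$ is at most the average of the $Y_n\circ F^{in}$, $0\le i<k$. So $p_n$ increases with $n$. Expanding the squares also gives
\begin{equation}\label{var}
\frac1L\sum_{i=0}^{L-1}\int(Y_n\circ F^{in}-Y_{Ln})^2\,d\Leb\le q_n.
\end{equation}
The sum of the $q_n$ over $n\le N/L$ telescopes, and is at most $10p_N$. Also $\Leb\{X_n\ge\alpha/4\}\le Cp_n$. We will use the following continuity property, with $X_n=\infty$ where it is not defined:
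\begin{equation}\label{cont}
\parbox{0.85\textwidth}{$\min(X_n,1)$ and $\min(X_n\circ F^{-n},1)$ vary by at most $M^{-n}$ between two points at distance at most $M^{-100n}$.}
\end{equation}
Indeed, we may assume that the value at one of the two points is less than $1$. Then $\sum W_j\le3n$ along its $n$ steps, by \eqref{weight}. By \eqref{local}, the two orbits stay $M^{-70n}$-close and the two derivatives differ by at most $M^{-30n}$. The weights are compared using the Lipschitz bounds on $\chi$ and $M^{-W}$.

\begin{lemma}\label{middle}
There is $p_*>0$, depending only on $\rho_0$ and $\Sigma$, such that $p_n\le p_*$ implies
\[\Leb\{\alpha/2\le X_n\le\beta_0/5\}\le C(q_n+M^{-n}).\]
\end{lemma}
\begin{proof}
Let $f$ be a fixed Lipschitz function of $X_n$ with values in $[0,1]$, equal to $1$ on $[\alpha/2,\beta_0/5]$ and to $0$ outside $[\alpha/4,\beta_0/4]$. Let $\tilde f=f\circ F^{(L-1)n}$. By \eqref{var}, both $\int(f-\tilde f)^2$ and the measure of $\{f>0,\ X_{Ln}>\beta_0/2\}$ are at most $Cq_n$. Where $X_{Ln}\le\beta_0/2$, Proposition~\ref{bridge} applies to the interval $[n,(L-1)n]$. With \eqref{cont} and the Cauchy--Schwarz inequality, we obtain
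\[\int f^2=\int f\tilde f+\frac12\int(f-\tilde f)^2\le C\Big(\int f+M^{-n}\Big)^2+Cq_n\le Cp_n\int f^2+C(q_n+M^{-n}).\]
For small $p_n$, the first term on the right is absorbed.
\end{proof}

Put $N_1=4Ln_0$. The \emph{scale} of an interval $J=[s,t]$ of length $|J|\ge N_1$ is the power of two $n$ with $4Ln\le|J|<8Ln$. Its \emph{flanks} are $[s-n/4,s+n/4]$ and $[t-n/4,t+n/4]$. We say that $J$ is \emph{fast} if $X(J)\le8\alpha|J|$. It is \emph{blocked} if it is fast and both flanks have shortfall greater than $\alpha n$.

\begin{lemma}\label{extend}
A fast interval of scale $n$ that is not blocked can be extended by $n/4$, on one side, to a fast interval.
\end{lemma}
\begin{proof}
Up to the factor $2\log M$, $d(s,t)$ is the distance between the images of a base point of the hyperbolic plane by $(DF^s)^{-1}$ and $(DF^t)^{-1}$. With $k=n/4$, Gromov's four point inequality gives
\[d(s,t)+d(t-k,t+k)\le1+\max\{d(s,t+k)+d(t-k,t),\ d(s,t-k)+d(t,t+k)\}.\]
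Suppose that the right flank has shortfall at most $\alpha n$. The left side exceeds the second entry of the maximum by at least $2k-X(s,t)-\alpha n>1$. So the maximum is the first entry, and
\[X(s,t+k)\le X(s,t)+\alpha n+1\le X(s,t)+8\alpha k.\]
The left flank is symmetric.
\end{proof}

Fix a power of two $N\ge n_0$. We \emph{mark} a time $j$ in each of these cases:
\begin{enumerate}
\item[(m1)] $X(j-N_1,j+N_1)>\alpha$;
\item[(m2)] $z_i\in\cC_n$ for some $n\ge1/\beta_0$ and some $i$ with $|i-j|\le n$;
\item[(m3)] $j$ lies in a blocked interval of length at most $N$.
\end{enumerate}
Let $\kappa(s,t)=\sum_{s\le j<t}(\one_{j\text{ marked}}+\chi_jW_j)$.

\begin{lemma}\label{determ}
For almost every orbit, $X(0,N)\le3\epsilon_MN+C(\kappa(0,N)+1)$.
\end{lemma}
\begin{proof}
We first show that, for $[s,t]\subset[0,N]$ of length $\ell\ge1$,
\begin{equation}\label{tenth}
\kappa(s,t)\le\alpha\ell\quad\Longrightarrow\quad X(s,t)\le\ell/10.
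\end{equation}
The interval contains an unmarked time, so by (m1) we may assume that $\ell>N_1$. Let $j\in[s,t)$ be unmarked. The interval of length $N_1$ centered at $j$ is fast. By (m3) and Lemma~\ref{extend}, we can extend it until it contains $s$ or $t$. Hence $X(s,j)\le16\alpha\ell$ or $X(j,t)\le16\alpha\ell$.

Let $i\le t$ be the largest time with $X(s,i)\le16\alpha\ell$. We may assume that $i<t$. Let $i'$ be the first unmarked time in $(i,t)$, or $i'=t$ if there is none. Then $i'-i\le2\alpha\ell$ and
\[X(i,t)\le X(i',t)+2\sum_{i\le j<i'}w_j\le30\alpha\ell.\]
Suppose that $X(s,t)>\ell/10$. Then $\Gamma:=d(s,i)+d(i,t)-d(s,t)\ge\ell/20$. Since $\Gamma\le2\min(d(s,i),d(i,t))$, both $i-s$ and $t-i$ are at least $n:=\lfloor\ell/100\rfloor\ge1/\beta_0$.

Let $\xi$ and $\tilde\xi$ be unit vectors at $z_i$ that are most contracted by $DF^{t-i}$ and by $DF^{s-i}$. Following $\tilde\xi$ from time $s$ to time $t$ shows that $|\Omega(\xi,\tilde\xi)|\le M^{-\Gamma}$. Let $w^+$ and $w^-$ be the sums of the weights over the $n$ steps after and before $i$. They are at most $\Gamma/2$. Pulling back from times $t$ and $s$, we get
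\[|DF^n\xi|\le M^{X(i,t)-w^+},\qquad|DF^{-n}\xi|\le|DF^{-n}\tilde\xi|+M^{w^--\Gamma}\le2M^{X(s,i)-w^-}.\]
So $z_i\in\cC_n$. By (m2), at least $2n>\alpha\ell$ times in $[s,t)$ are marked. This contradiction proves \eqref{tenth}.

Call $j\in(0,N)$ a \emph{cut} if $\kappa(s,j)\le\alpha(j-s)$ and $\kappa(j,t)\le\alpha(t-j)$ whenever $0\le s<j<t\le N$. By the maximal inequality, at most $2\kappa(0,N)/\alpha$ times in $(0,N)$ are not cuts. At a cut, $z_{j-1}$ and $z_j$ are good. For $j<t<N$, the sine of the angle between the directions at $z_j$ most contracted by $DF^{t-j}$ and by $DF^{t+1-j}$ is at most
\[M^{w_t-d(j,t)-d(j,t+1)}\le M^{-(t-j)},\]
by \eqref{tenth}. So all these directions have slope $-\theta'+o(1)$. In the same way, the directions most contracted by backward iterates have slope $o(1)$. The angle between the two is bounded below, and therefore
\[X(0,t)\le X(0,j)+X(j,t)+\epsilon_M\qquad(j<t\le N).\]
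Split $[0,N]$ at all the cuts. A piece of length one starting at a cut $j$ has shortfall at most $2\epsilon_M+2\chi_jW_j$. The other pieces have total length at most $C(\kappa(0,N)+1)$, and on them we bound $X$ by $\sum w_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{crit}]
We estimate the probability that a given time $j$ is marked. If $z_i\in\mathcal G$ for all $|i-j|\le N_1$, then $X(j-N_1,j+N_1)=o(1)$. So (m1) has probability at most $Cn_02^{-n_0}$. By Proposition~\ref{cancel}, (m2) has probability $o(1)$.

Case (m3) does not occur if $N<N_1$. Otherwise, assume that $p_{N/4}\le p_*$. A blocked interval of scale $n$ contains $s',t'\in\frac n4\Z$ with $t'-s'\ge Ln$ and
\[X(s',t')\le\beta_0n/10,\qquad X(s'-n,s')>\alpha n,\qquad X(t',t'+n)>\alpha n.\]
For given $j$ and $n$ there are at most $C$ possible pairs $(s',t')$. Apply Proposition~\ref{bridge} on $[s',t']$, with $f$ and $\tilde f$ the indicator functions of
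\[\{X_n\circ F^{-n}>\alpha\}\qquad\text{and}\qquad\{X_n\circ F^{-n}\le\beta_0/10,\ X_n>\alpha\}.\]
By \eqref{cont}, $\int f^*\le Cp_n$. Where $\tilde f^*=1$, either $\alpha/2\le X_n\le\beta_0/5$, or $X_n>\beta_0/5$ and $X_n\circ F^{-n}\le\beta_0/8$. So $\int\tilde f^*\le C(q_n+M^{-n})$, by Lemma~\ref{middle} and \eqref{var}. We sum over $n\le N/(4L)$, and find that (m3) has probability at most $Cp_{N/4}^2+o(1)$.

By (H2), $\int\chi W\le W_*2^{-n_0}+o(1)$. All these bounds are uniform in $N$. Given a small $\delta>0$, take $n_0$ and then $M$ large. Lemma~\ref{determ} gives
\[p_N\le2\int X_N\,d\Leb\le\delta+Cp_{N/4}^2,\]
where the last term is absent if $N<N_1$. Since $C$ does not depend on $n_0$, induction shows that $p_N\le2\delta\le p_*$ and $\int X_N\le\delta$ for all powers of two $N\ge n_0$.

By the subadditive ergodic theorem, $X_N$ converges in $L^1$ to $\bar w-\Lambda_F/\log M$, where $\bar w$ is the Birkhoff average of $w$. We may also assume that $\|w-1\|_{L^1}\le\delta$. Hence $\|\Lambda_F/\log M-1\|_{L^1}\le2\delta$.
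\end{proof}

\section{Application of the criterion}\label{S3}
We use units in which $m_2=l_1+l_2=2E=1$, so that gravity equals $g$. It is enough to consider a sequence of parameters as in Theorem~\ref{main} with $r\to0$. Put
\[\varepsilon=r/g,\qquad M=g^3/r^2\in[r^{-1/2},r^{-2}].\]
Below, $\nu$ is a large absolute constant, and $A$ is chosen after $\nu$. The exponents denoted by $C$ depend on neither.

\subsection{From the pendulum to a billiard}
Let $J,p_\psi$ be the momenta conjugate to $\vartheta,\psi$, and put
\[\cI=|Q|^2+\mu l_1^2,\quad\cB=l_2^2+l_1l_2\cos\psi,\quad\cD=l_1^2l_2^2(\sin^2\psi+\mu),\quad\cV=\Im(Q+\mu Q_1).\]
The Hamiltonian is $\frac12J^2/\cI+\frac12(\cI/\cD)(p_\psi-\cB J/\cI)^2+g\cV$. So the energy level is
\begin{equation}\label{level}
(p_\psi-\cB J/\cI)^2=\cD\cY/\cI,\qquad\text{where }\cY:=1-2g\cV-J^2/\cI.
\end{equation}
Where $\cY>0$, the angle $\psi$ is monotone and can be taken as time. Then $(\vartheta,J)$ follows the Hamiltonian
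\begin{equation}\label{reduced}
-\cB J/\cI\mp\sqrt{\cD\cY/\cI}.
\end{equation}
This equation still makes sense for $\mu=0$. In that case $\cY$ is the squared radial velocity of $Q$. Since $|Q|$ is extremal at $\psi\in\pi\Z$, the equation describes free fall with elastic reflections on the circles $|Q|=1$ and $|Q|=r$.

We use the section $\{\psi=0,\ |J|\le20g\}$. It consists of two annuli, according to the sign of $\dot\psi$, and $P$ denotes its return map. To a point $(\vartheta,J)$ we associate the parabola of energy $\frac12$ that enters the unit disk at $e^{i\vartheta}$ with angular momentum $J$. At its point closest to the origin, let $a$ be its direction, $gj$ its angular momentum and $\varrho$ its distance to the origin. Then $(a,j)$ are analytic coordinates on each annulus, and $d\vartheta\wedge dJ=g\,da\wedge dj$. Since $\dot J=-g\Re Q$ along the parabola,
\begin{equation}\label{coord}
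a=\vartheta+\pi+O(g),\qquad j=J/g-\tfrac12\cos\vartheta+O(g).
\end{equation}
Put $b=j/\varepsilon$ and $\Sigma=\{|b|<1\}$. If time is counted from the closest point, then along the parabola
\begin{equation}\label{parabola}
|Q(t)|^2=\varrho^2+t^2(1+O(g)),\qquad\varrho^2=r^2b^2(1+O(g^2)).
\end{equation}
This remains true for bounded complex $(a,j)$, with $|Q|^2$ continued holomorphically.

Let $P_0$ be the map of the gravitational billiard in the unit disk, without the inner circle. Let $S$ be the symplectic map that sends a parabola hitting the inner circle to the reflected parabola. At scale $r$ the parabolas tend to straight lines. So, in the coordinates $(a,b)$, the map $S$ tends to $(a+\theta(b),b)$ locally uniformly on $\C\times\D$. In the formulas below we do not distinguish the two annuli.

We will often use the following consequence of the variation of constants formula, valid for holomorphic maps and differential equations and for large $T$.
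\begin{equation}\label{pert}
\parbox{0.85\textwidth}{Consider an orbit of duration at most $T$. Suppose that the equation is bounded by $T$ on its complex $1/T$-neighborhood, and that the derivative between any two times is bounded by $T$. Then a change of size $\zeta\le T^{-10}$ in the equation and in the initial point moves the orbit by at most $T^3\zeta$.}
\end{equation}

\begin{lemma}\label{limit}
Let $\delta=\min(1,|\varrho/r-1|)$, and let $A$ be large.
\begin{enumerate}
\item[\rm(i)] On the complex domain $|\Im a|\le3$, $|j|\le10$, the map $P$ extends holomorphically with
\[P=P_0+O(r^\nu)\ \text{ if }|\Re b|-2|\Im b|\ge1+g,\qquad P=P_0\circ S+O(r^\nu)\ \text{ if }|b|\le1-g.\]
\item[\rm(ii)] There is a function $s\ge0$, supported in $\{||b|-1|\le g\}$, with $\int s\,da\,db\to0$, such that $P$ is $(r\delta)^{-C}e^{Cs}$-regular at almost every real point with $|j|\le10$. Moreover $P$ sends almost every point of $\{|b|\le2\}$ into $P_0(\{|b|\le3\})$.
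\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta_0=\mu^{1/A_0}$, where $A_0$ is a large absolute constant and $A\gg A_0,\nu$. In particular $\delta_0\le r^{10}$.

\emph{Orbits that do not graze.} Take a real point with $\delta\ge\delta_0$. If $\varrho<r$, then $\cY\ge\delta/2$ along the billiard orbit by \eqref{parabola}, and we use equation \eqref{reduced} for the whole passage. If $\varrho>r$, we use \eqref{reduced} where $|Q|\ge\frac12$, and the Cartesian coordinates of $Q$ where $|Q|\le\frac12$. There
\[\vartheta=\arg Q\pm\arccos\frac{|Q|^2+l_1^2-l_2^2}{2l_1|Q|},\]
which is singular only at $|Q|^2\in\{0,r^2,1\}$. The Lagrangian is that of free fall plus $\mu(\frac12l_1^2\dot\vartheta^2-gl_1\sin\vartheta)$.

In both cases, the equations for $\mu$ and for $0$ differ by at most $\sqrt\mu\,(r\delta)^{-C}$ on a complex neighborhood of width $(r\delta)^C$ of the billiard orbit. That orbit is made of parabolas, and $\cY\ge\delta/2$ wherever $\psi$ is the time. So its derivatives are bounded by $(r\delta)^{-C}$. By \eqref{pert}, $P$ is $(r\delta)^{-C}$-regular and within $\sqrt\mu\,(r\delta)^{-C}$ of the billiard map. The same comparison holds, forward and backward, from any intermediate state with $\cY\ge\delta_0$.

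This argument also proves (i), with $g$ in place of $\delta$. Indeed, \eqref{parabola} gives $\Re|Q(t)|^2\ge r^2(1+g)$ for real $t$ in the first case of (i), and $|\cY|\ge g/2$ for real $\psi$ in the second.

\emph{Grazing orbits.} Suppose that $\delta<\delta_0$. Outside $\{|Q|\le1.1r\}$ the orbit follows parabolas, as above. So it enters and leaves $\{|Q|\le3r\}$ with $|J|\le2r$, and its outer parts are $r^{-C}$-regular. Almost every such orbit does leave, since the volume is finite.

Inside $\{|Q|\le3r\}$, put $\psi=\pi+rx$ and $J=r\hat b$. Up to a change of time, the motion is the flow of
\[\tfrac12(p_\psi-\cB J/\cI)^2-\tfrac12\cD\cY/\cI\]
on its zero level, in the canonical variables $(\vartheta,\hat b;x,p_\psi)$. The functions $(\cI/r^2)^{\pm1}$, $\cB/r$ and $\cD/r^2$ are uniformly bounded on a fixed complex neighborhood of this region, and so is the new Hamiltonian. Entry and exit are uniformly transverse. Let $s$ be the duration of the passage in the new time, and put $s=0$ if $\delta\ge\delta_0$. By Gronwall's lemma, the passage is $e^{C(1+s)}$-regular.

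The integral $\int s\,da\,db$ is the volume swept by these passages, for the invariant measure
\[\frac{d\vartheta\,d\hat b\,dx}{\sqrt{\cD\cY/\cI}}\le C\,\frac{d\vartheta\,d\hat b\,dx}{\sqrt{(x^2+\mu)\cY}}.\]
At a swept state, either $\cY<\delta_0$, or the parabola with the same $\vartheta,\psi,J$ and the same sign of $\dot\psi$ has $\delta\le2\delta_0$. Otherwise the backward comparison would give $\delta>\delta_0$ at the initial point. For fixed position and signs, $\varrho^2/r^2$ has derivative of order one with respect to $\cY$, because $(|Q|^2)''=2+O(g)$ along parabolas. So, for given $(\vartheta,x)$, the swept values of $\hat b$ have measure $O(\delta_0)$. The integral of $\cY^{-1/2}d\hat b$ over them is $O(\sqrt{\delta_0})$. Hence
\[\int s\,da\,db\le C\mu^{1/(2A_0)}\log(1/\mu)\to0.\qedhere\]
\end{proof}

\subsection{Slow precession and invariant tori}\label{Skam}
Let $h(a,j)=(j-\frac12\cos a)^2+\cos^2a$, and let $\phi_H^t$ denote the flow $\dot a=\partial_jH$, $\dot j=-\partial_aH$.

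\begin{lemma}\label{normal}
There is a real analytic function $H=-2h+O(g)$, on a fixed complex neighborhood of $\{|j|\le5\}$, such that
\[P_0^2=\phi_H^g+O(r^\nu),\qquad H\circ P_0=H+O(r^\nu).\]
\end{lemma}
\begin{proof}
Consider the parabola from $e^{i\vartheta}$ to $e^{i\vartheta'}$, where $\vartheta'=\vartheta+\pi+u$. Its chord is $l=2\cos(u/2)$. Its duration $t$ satisfies $l^2/t^2+g^2t^2/4=1-g(\sin\vartheta+\sin\vartheta')$. The action, which is a generating function of $P_0$, is
\[\int|\dot Q|^2dt=\frac{l^2}t+\frac{g^2t^3}{12}=2-\frac{u^2}4+gu\cos\vartheta-\frac{g^2}3+O\big((|u|+g)^3\big).\]
With $I=J/g$, this gives
\[\vartheta'=\vartheta+\pi+2g(\cos\vartheta-I)+O(g^2),\qquad I'=I+2g\sin\vartheta\,(I-\cos\vartheta)+O(g^2).\]
Hence $P_0^2(\vartheta,I)=(\vartheta-4gI,\ I-4g\sin\vartheta\cos\vartheta)+O(g^2)$. To first order this is the time $g$ map of $-2(I^2+\cos^2\vartheta)$, which equals $-2h+O(g)$ by \eqref{coord}.

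Thus $P_0^2$ is an exact symplectic family, analytic in $g$ and equal to the identity at $g=0$. Such a family is the time $g$ map of a Hamiltonian that is a formal power series in $g$, unique up to a constant (see \cite{BG94}). Since $P_0$ commutes with $P_0^2$, it preserves this series up to a constant. The constant is zero because $P_0^2$ preserves the series. We truncate at an order larger than $\nu/\eta$.
\end{proof}

The function $h$ is the energy of a simple pendulum. Its critical points are nondegenerate, with values $0$ and $1$. For $h>1$ the period $\frac14\int_0^{2\pi}(h-\cos^2\vartheta)^{-1/2}d\vartheta$ has nonzero derivative. We use the KAM theorem in this form \cite{Mo62,Po82}: if exact symplectic analytic maps converge, on a complex neighborhood of an annulus, to an integrable twist map, then their invariant circles carrying irrational rotations fill all but $o(1)$ of the annulus.

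On $\{4\le h\le9\}$ we have $|j|\ge1$. There $P$ exchanges the two annuli of the section, and $P^2$ is exact symplectic. By Lemmas~\ref{limit} and~\ref{normal}, $P^{2\lfloor1/g\rfloor}$ tends to $\phi^1_{-2h}$, so the KAM theorem applies to it. If $\Gamma$ is one of its circles, then $P^2(\Gamma)$ meets $\Gamma$ by exactness, and equals $\Gamma$ by minimality. These circles give invariant tori of the flow. They fill an area at least $cg$ for $d\vartheta\,dJ$, and the return time is close to $2$. The Liouville volume of the energy level is
\begin{equation}\label{vol}
2\pi\iint\sqrt\cD\,d\vartheta\,d\psi=4\pi^2+o(1).
\end{equation}
So the tori have measure at least $cg$. This proves item 2 of Theorem~\ref{main}.

Choose two of these circles in one annulus, one on each side of $\{j=0\}$. Let $\cA$ be the union of the region between them and the region between their images by $P$. By Lemma~\ref{limit}, $P$ maps $\{h\le\frac32\}$ into $\{h\le2\}$, up to a null set. On the rest of $\cA$ it is a diffeomorphism close to $P_0$, which preserves $\partial\cA$. So $\cA$ is invariant, and it contains $\Sigma$.

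We let $F$ be the first return map of $P$ to $\Sigma$, on the open set of full measure where the return time is locally constant.

\subsection{Most flights are shears: proof of (H1)}\label{SH1}
\emph{The charts.} We have $h(x,0)=\frac54\cos^2x$. So $H'(x):=\partial_aH(x,0)$ tends to $\frac52\sin2x$, and we take $Z=\frac\pi2\Z$. Define
\[\Phi^-(x,y)=\phi_H^{-\varepsilon y/H'(x)}(x,0),\qquad\Phi^+=S^{-1}\circ\Phi^-,\]
read in the coordinates $(a,b)$. The first map is symplectic, since time and energy are conjugate. Both charts have the required limits.

\emph{The flights.} Let $x\notin Z$ with $h(x,0)\ne1$. The orbit of $(x,0)$ under $H$ is closed, with period $T_*(x)$. It crosses $\{j=0\}\cup P_0^{-1}\{j=0\}$ transversally at four points, given in the limit by $I=\pm\frac12\cos\vartheta$. The crossings occur at the times
\[T_{k,\iota}(x)=kT_*(x)+T_\iota(x),\qquad k\ge0,\qquad0=T_0<T_1<T_2<T_3<T_*.\]
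We claim that, for $(k,\iota)\neq(0,0)$, the limit of $T_{k,\iota}$ as $g\to0$ is a nowhere locally constant analytic function of $x$. Two opposite arcs, among the four, approach the saddles as $h\to1$, and their travel time tends to infinity. Each of the other two has travel time
\[\frac14\int_{u^2\le4/5}\frac{du}{\sqrt{(1-u^2)(1-hu^2)}},\]
which strictly increases with $h$. This proves the claim.

We now remove from $\T$ a set of arbitrarily small measure. First we remove neighborhoods of $Z$, of $\{h(x,0)=1\}$ and of the remaining zeros of $\lim T_*'$. Then $|T_{k,\iota}'|\asymp k$ for large $k$. For the finitely many other pairs $(k,\iota)\neq(0,0)$, we remove neighborhoods of the zeros of $\lim T_{k,\iota}'$. From now on, $x$ lies in the remaining compact set or in a small complex neighborhood of it.

Consider the points $P_0^n\Phi^-(x,y)$ with $1\le n\le r^{-3}$, and write $n=2q$ or $n=2q+1$. By Lemma~\ref{normal} and \eqref{pert}, such a point has $|j|\le\sqrt\varepsilon$ only if $gq$ is close to some $T_{k,\iota}(x)$. It is then $O(r^{\nu-C})$-close to $\Phi^-(\varphi_\iota(x),\hat y)$, where $H(\varphi_\iota(x),0)=H(x,0)$ and
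\[gq-\frac{\varepsilon y}{H'(x)}=T_{k,\iota}(x)-\frac{\varepsilon\hat y}{H'(\varphi_\iota(x))}.\]
Since $\varphi_\iota'=H'/H'\circ\varphi_\iota=\pm1+o(1)$, this reads
\begin{equation}\label{flight}
\hat y=\frac{y+K(x)}{\varphi_\iota'(x)},\qquad K(x)=\frac{H'(x)\,(T_{k,\iota}(x)-gq)}\varepsilon.
\end{equation}
We call such a point a \emph{pass} of index $k$. Its coordinate $b$ is $(1+o(1))\hat y+o(1)$. We can also write
\[|\hat y|=(1+o(1))\frac{|\zeta_{k,\iota}-q|}\ell,\qquad\zeta_{k,\iota}=\frac1g\Big(T_{k,\iota}(x)+\frac{\varepsilon y}{H'(x)}\Big),\qquad\ell=\frac r{g^2|H'(x)|}.\]
Note that $\ell\to0$, because $g>r^{1/2-\eta}$.

\emph{The measure estimate.} Take an admissible sequence of graphs over $B$, and write its points as $\Phi^+(x,y)$. Along it, $dx/db=\theta'(b)+o(1)$ and $dy/db=1+o(1)$. So the removed values of $x$ account for a proportion at most $\rho$, if the removed set is small enough.

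Cut the rest into intervals of length bounded below, on each of which $\ell$ and the derivatives of all the $\zeta_{k,\iota}$, $(k,\iota)\ne(0,0)$, vary by a factor at most $2$. These derivatives tend to infinity. So, on such an interval, each $\zeta_{k,\iota}$ mod $1$ has a distribution with density bounded by an absolute constant. The same holds for $\zeta_{k,\iota}\pm\ell$ and for $T_*/g$. The crossing $(0,0)$ gives no pass with bounded $\hat y$, since there $q\ge1$.

Let $\ell_0$ be a value of $\ell$ on the interval, and let $k_+=\lfloor1/(\sqrt\rho\,\ell_0)\rfloor$. We exclude the points having one of these properties:
\begin{enumerate}
\item there is a pass of index $k\le\sqrt\rho/\ell_0$ with $|\hat y|\le2$;
\item there is a pass of index $k\le k_+$ with $||\hat y|-1|\le20\rho$;
\item there is no pass of index $k\le k_+$ with $|\hat y|\le\frac12$.
\end{enumerate}
Each pair $(k,\iota)$ contributes a proportion at most $C\ell_0$ to the first property and $C\rho\ell_0$ to the second. So both have proportion at most $C\sqrt\rho$.

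For the third, Dirichlet's theorem gives a reduced fraction $m'/m$ with $m\le k_+$ and $|T_*/g-m'/m|\le1/(mk_+)$. The numbers $kT_*/g$, $1\le k\le m$, are then $2/m$-dense mod $1$. If $m\ge12/\ell_0$, there is a pass with $|\hat y|\le\frac12$. The values of $T_*/g$ mod $1$ with $m<12/\ell_0$ have measure at most $24/(\ell_0k_+)\le C\sqrt\rho$. In total we have excluded a proportion at most $\omega(\rho):=C\sqrt\rho$, with $C$ absolute.

\emph{The remaining points are good.} Let $\Phi^+(x_0,y_0)$ be one of them. Its first pass with $|\hat y|<1$ has index $k\asymp g^2/r$ and satisfies $|\hat y|\le1-20\rho$. All earlier passes have $|\hat y|\ge1+20\rho$. Take $\varphi$ and $K$ from \eqref{flight} for this first pass, and put
\[\lambda=kH'(x_0)T_*'(x_0)/\varepsilon,\qquad\text{so that }|\lambda|\asymp M.\]
Since $T_{k,\iota}(x_0)-gq=O(\varepsilon)$, items 1 and 2 of Definition~\ref{good} hold for some $\sigma$ depending only on $\rho$ and $B$.

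Let $(x,y)$ range over the complex bidisk $D$. In action--angle coordinates, we see that its orbit under $H$ stays within $O(k/|\lambda|+\varepsilon)=O(\varepsilon)$ of the real orbit. By \eqref{flight}, the number $\hat y$ of each earlier pass moves by at most $3\rho$. So all intermediate points satisfy $|\Re b|-2|\Im b|\ge1+10\rho$. The second case of Lemma~\ref{limit}(i) applies to the first step, and the first case to all the others. By \eqref{pert},
\[(\Phi^-)^{-1}\circ F\circ\Phi^+=\cL+O(r^{\nu-C})\quad\text{on }D.\]
For large $\nu$ the error is less than $M^{-20}$. This proves (H1).

\subsection{The remaining flights have small weight: proof of (H2)}
Let $\cN=\{||b|-1|\le3g\}$, and let $\cN'$ be the $r$-neighborhood of the critical points of $H$, in the coordinates $(a,j)$. Call the points of $\cA\setminus(\Sigma\cup\cN\cup\cN')$ \emph{ordinary}.

Let $X_H$ be the Hamiltonian vector field of $H$. In the frame $(X_H,X_H^\perp/|X_H|^2)$, the derivative of its flow is unipotent, and the off-diagonal entry grows at rate $O(|X_H|^{-2})$. So $\|D\phi_H^t\|=O((1+t)r^{-4})$ along an orbit that stays $r/4$ away from the critical points. We apply Lemma~\ref{limit}(i), Lemma~\ref{normal} and \eqref{pert}, by induction on the length. A string of at most $r^{-3}$ consecutive ordinary points stays $r^2$-close to such an orbit at even times. The corresponding iterate of $P$ is $r^{-C}$-regular, and the strings starting $r^C$-close to it avoid $\Sigma$.

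Let $n(z)$ be the return time of $z\in\Sigma$. Cut its flight into single non-ordinary steps and strings of this kind, as long as possible. Lemma~\ref{limit}(ii) applies to the single steps. To keep the return time constant on a ball, we also need the distance from these points to $\partial\Sigma$, which is $||b|-1|$. Regularity constants multiply, and $\log M\asymp\log(1/r)$. Therefore
\[W(z)\le C+C\sum_{0\le i<n(z)}f(P^iz),\qquad f=r^3+\one_{\cN'}+\one_{\cN}\Big(1+\frac{s+|\log\delta|+\big|\log||b|-1|\big|}{\log M}\Big).\]
The flights are disjoint and lie in $\cA$. So the integral of the sum over $\Sigma$, for $da\,dj$, is at most $\int_\cA f\,da\,dj=O(r^2)+o(\varepsilon)$. The area of $\Sigma$ is $8\pi\varepsilon$, and $r^2=o(\varepsilon)$. This proves (H2).

\subsection{Proof of Theorem~\ref{main} and Remark~\ref{quant}}
Item 2 was proved in \textsection\ref{Skam}. By Theorem~\ref{crit}, $\Lambda_F/\log M\to1$ in $L^1(\Sigma)$.

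The orbits of the pendulum that meet $\Sigma$ form a suspension over $F$. Its roof function is integrable, since the volume is finite. Let $\bar t$ be the Birkhoff average of the roof. The set $\Sigma$ is relatively compact in a transverse section, so the exponent of the flow satisfies $\Lambda\,\bar t\ge\Lambda_F$ almost everywhere on $\Sigma$. The area of $\Sigma$ for $d\vartheta\,dJ$ is $8\pi r$. By \eqref{vol} and Pesin's formula, the metric entropy is at least
\[\frac1{4\pi^2+o(1)}\int_\Sigma\Lambda_F\,d\vartheta\,dJ=\Big(\frac2\pi+o(1)\Big)\,r\log M>0.\]
This proves item 1 and the entropy bound.

Finally, by \textsection\ref{SH1}, a fixed proportion of the points of $\Sigma$ have flights of index $k\asymp g^2/r$, hence of duration at least $cg/r$. All but a proportion $o(1)$ of them have $\Lambda_F>0$. Their flights fill a volume at least $c'r\cdot g/r=c'g$. So $\{\Lambda>0\}$ has measure at least a constant times $g$. \qed

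\end{document}
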